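\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bR}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\Hol}{\mathrm{Hol}_{\mathrm{nc}}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\les}{\lessapprox}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Var}{Var}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\title{On the number of holomorphic maps onto a fixed curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

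\begin{document}

\begin{abstract}
Motivated by Heier's conjecture on the effective de Franchis theorem, we show that the number of holomorphic maps onto a fixed curve is subexponential in the genus of the source. For every compact Riemann surface $Y$ of genus at least two, there are $C,\delta>0$ such that a compact Riemann surface of genus $g$ has at most $\exp(Cg^{1-\delta})$ nonconstant holomorphic maps to $Y$.

We attach an arithmetic height to a minimal counterexample and bound it from both sides. The two bounds, which are incompatible, come from the arithmetic Hodge index theorem combined with a study of probability measures on the set of maps.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In \cite{dF13}, de Franchis proved that the set $\Hol(X,Y)$ of nonconstant holomorphic maps between compact Riemann surfaces is finite when $Y$ has genus at least two. The \emph{effective de Franchis problem} asks how its cardinality can grow with the genus $g$ of $X$. For $X=Y$, Hurwitz's bound $84(g-1)$ is linear.

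The general bounds are much larger. Howard--Sommese \cite{HS83} and Kani \cite{Kan86} obtained estimates which also allow the target to vary. For a fixed target, Tanabe \cite{Tan99} proved the bound $(cg)^{2g}$, and further estimates are due to Naranjo--Pirola \cite{NP07}, Chamizo--Fuertes \cite{CF11} and Chamizo \cite{Cha19}. See \cite{Tan26} for a recent bound with varying target. All of these bounds are at least exponential in $g$, while the known examples grow about linearly; see the discussion by Chen and Salter \cite[\S6.2]{CS23}. Heier asked for the true dependence on $g$ and conjectured that it is polynomial \cite[Conjecture~2.2]{Hei05}. Our main result shows that the growth is subexponential for every target.

\begin{thm}\label{main}
Let $Y$ be a compact Riemann surface of genus $\gamma\geq2$. There are $\delta=\delta(\gamma)>0$ and $C=C(Y)$ such that every compact Riemann surface $X$ of genus $g$ satisfies
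\[
 \#\Hol(X,Y)\leq\exp\bigl(Cg^{1-\delta}\bigr).
\]
\end{thm}

Equivalently, $Y$ has at most this many nonconstant points over any complex function field of genus $g$. We do not reach the polynomial bound, and Heier's conjecture remains open.

Let us explain the difficulty. A map to $Y$ is determined by its action on homology, hence by a vector in a lattice of rank $O(g)$. Vectors of distinct maps of the same degree make a definite angle, as in Mumford's gap principle \cite{Mum65}. This gives an exponential bound. But a sphere of dimension $g$ does contain exponentially many separated points, so a further constraint is needed.

We find it in arithmetic. After specialization, $X$ and $Y$ are defined over a number field. Each map $f$ pulls back the N\'eron--Tate line bundle of $Y$ to a metrized line bundle on $X$. We let $H$ be the largest intersection number of two such bundles, suitably normalized. Theorem~\ref{main} follows from two incompatible statements about a minimal counterexample, whose precise setting is given in \S\ref{setting}.

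\begin{thm}[=Theorems~\ref{upper} and \ref{lower}]
For a minimal counterexample of large genus, and for $\delta$ small, one has both
\begin{enumerate}
\item $H\leq g^{1/5}$;
\item $H>g^{1/5}$.
\end{enumerate}
\end{thm}

For (1), arithmetic self-intersection is a nonnegative quartic form on the space of maps from $X$ to the Jacobian of $Y$. When $H$ is large, the maps to $Y$ are approximate zeros of this form. Using an auxiliary section on $X\times X$, in the manner of Vojta and Bombieri \cite{Voj91,Bom90}, we show that the form has few large eigenvalues. Such a form can have very many approximate zeros only if they are degenerate on average, and this is ruled out by $\gamma\geq2$.

For (2), if $H$ is small, the Hodge index theorem prevents the pulled back differentials from concentrating at the archimedean places. We use Eldan's stochastic localization \cite{Eld13} to deduce that the jet of a suitable random map at a random point is nearly Gaussian. This contradicts a differential equation satisfied by all maps to $Y$.

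\subsection*{Organization of the paper}
In \S\ref{prelim} we recall the facts on heights that we need and reduce to number fields. In \S\ref{equations} we construct equations of small height and the auxiliary section. We study the intersection form in \S\ref{spectrum}, and prove a general statement on quartic forms in \S\ref{quartic}. The two bounds for $H$ are proved in \S\ref{secupper} and \S\ref{seclower}. We close with two questions in \S\ref{discuss}.

\section{Preliminary}\label{prelim}

\subsection{Basics on heights}
We use integrable adelic line bundles with real coefficients; our references are \cite{Zha95,YZ21}. Heights and intersection numbers are normalized so as not to depend on the number field. Places $v$ carry the usual weights $n_v$, and the archimedean weights add up to one. A real number $c$ also denotes a trivial bundle with constant metrics and height $c$. A bundle is \emph{nef} if its metrics are semipositive and its height function is nonnegative. Intersection numbers of nef bundles are nonnegative. For a nonzero section $s$ of $L$ on a variety of dimension $e$,
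\begin{equation}\label{induction}
 \bar M_1\cdots\bar M_e\cdot\bar L=\bar M_1\cdots\bar M_e\cdot\operatorname{div}s
 -\sum_vn_v\int\log\|s\|_v\,c_1(\bar M_1)\cdots c_1(\bar M_e).
\end{equation}

\begin{thm}[Hodge index theorem \cite{Fal84,Hri85,YZ17}]\label{hodge}
On a curve, $\bar N\cdot\bar N\leq0$ if $\deg N=0$. If $\bar N$ has zero curvature at all places, then $-\bar N\cdot\bar N$ is the N\'eron--Tate pairing of $N$ with itself.
\end{thm}

Thus the intersection form has at most one positive direction. In particular, for nef bundles,
\begin{equation}\label{lorentz}
 (\bar N\cdot\bar N')(\bar B\cdot\bar B)\leq2(\bar N\cdot\bar B)(\bar N'\cdot\bar B).
\end{equation}

\begin{thm}[Zhang \cite{Zha95}]\label{zhang}
Let $\bar N$ be nef of positive degree on a curve. The essential minimum of $h_{\bar N}$ lies between $\bar N\cdot\bar N/(2\deg N)$ and $\bar N\cdot\bar N/\deg N$.
\end{thm}

\begin{thm}[Absolute Siegel lemma {\cite[Lemme~4.7]{DP99}}]\label{siegel}
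A system of $p$ homogeneous linear equations over $\Qb$ in $q>p$ unknowns, each of height at most $h$, has a nonzero solution of height at most $\frac p{q-p}(h+\log q)+\log q+1$.
\end{thm}

Let $\bar{\mathcal O}(1)$ be the bundle on $\bP^1$ with the Weil metrics, and let $u$ be a nonconstant function on a curve. By equidistribution of roots of unity \cite{CL06}, $\bar N\cdot u^*\bar{\mathcal O}(1)$ is the limit of $\sum_{u(p)=\zeta}h_{\bar N}(p)$ as the order of $\zeta$ grows. Since a height of negative degree is unbounded below, we get
\begin{equation}\label{positive}
 h_{\bar N}\geq0\quad\Longrightarrow\quad\deg N\geq0\ \text{ and }\ \bar N\cdot u^*\bar{\mathcal O}(1)\geq0.
\end{equation}

\subsection{Basics on the target curve}\label{target}
Fix a basis $\omega_1,\dots,\omega_\gamma$ of $H^0(Y,K_Y)$.

\begin{lem}\label{jets}
Put $w=98(\gamma-1)$. There are polynomials $R_1,\dots,R_\gamma$ of degree less than $w$ with the following property. If $\phi$ is a holomorphic map from a disc to $Y$ and $\phi^*\omega_i=\varphi_i(z)\,dz$, then
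\[
 \varphi_i^w=R_i\bigl((\varphi_j,\varphi_j',\varphi_j'')_{j\leq\gamma}\bigr).
\]
\end{lem}

\begin{proof}
For sections $a,b$ of $K_Y^e$, the bracket $[a,b]=ab'-a'b$ is a section of $K_Y^{2e+1}$, and it commutes with pullback. Let $U\subset H^0(K_Y^3)$ be spanned by the triple products and the brackets of the $\omega_i$. At every point some differential is nonzero, and another one vanishes to order one or two. Hence $U$ contains a section which is nonzero there and a section with a simple zero there. So the span of $[U,U]\subset H^0(K_Y^7)$ has no base point.

Choose $\alpha,\beta$ in this span without common zero. The map $\beta/\alpha$ has degree $n=14(\gamma-1)$, and the characteristic polynomial of $\omega_i^7/\alpha$ gives a relation
\[
 \omega_i^{7n}+\sum_{j=1}^nc_j(\alpha,\beta)\,\omega_i^{7(n-j)}=0
\]
with $c_j$ homogeneous of degree $j$. The pullbacks of $\alpha$ and $\beta$ have degree at most $6$ in the $\varphi_j,\varphi_j',\varphi_j''$.
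\end{proof}

Embed $Y$ in its Jacobian $J$ by $p\mapsto p-\xi$, where $(2\gamma-2)\xi=K_Y$. Fix nonconstant generators $y_1,y_2$ of the function field of $Y$, and a symmetric theta divisor $\Theta$. Fix a basis $s_0,s_1,\dots$ of $H^0(J,4\Theta)$ with $s_i(0)=0$ for $i\geq1$.

We now reduce to number fields. Spread out these data, the $R_i$, and the finitely many sections and isomorphisms of line bundles on $Y$, $Y^2$ and $J$ used below, over a finitely generated ring $R\subset\mathbb C$. After inverting an integer $n_0$, the ring $R$ is finite over a polynomial ring $\mathbb Z[1/n_0][t_1,\dots,t_e]$. Call a homomorphism $R\to\Qb$ \emph{admissible} if it sends every $t_i$ to a root of unity. These points are Zariski dense. By Chevalley's theorem, any complex curve $X$ with finitely many distinct nonconstant maps to $Y$ can therefore be specialized to $\Qb$ above an admissible point. This keeps the genus and keeps the maps distinct. So it suffices to prove Theorem~\ref{main} over $\Qb$, uniformly for the admissible specializations. From now on $Y$ is one of them.

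Admissible points are integral away from $n_0$. At the remaining places, all their conjugates lie in a fixed compact subset of the analytic space of $R$. Canonical metrics are model metrics away from $n_0$, and elsewhere they vary continuously in the family, since Tate's limit is locally uniform. Consequently the sup norms of our fixed sections, and the ratios of canonical and model metrics, are bounded by numbers $C_v\geq1$ with $\sum n_v\log C_v\leq C$. Here and below, $C$ and $c$ denote positive constants independent of $X$ and of the specialization. In particular, with $\langle\,,\rangle$ the N\'eron--Tate pairing on $J$, any two of the functions
\begin{equation}\label{compare}
 1+\langle p,p\rangle,\qquad1+h(y_j(p)),\qquad1+h(\omega_1(p):\dots:\omega_\gamma(p))
\end{equation}
on $Y(\Qb)$ have ratio at most $C$.

\begin{lem}\label{schwarz}
If $\phi$ is an analytic map from the open unit disc to $Y$ at a place $v$, then $|(\phi^*\omega_i/dz)(0)|_v\leq C_v$.
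\end{lem}

\begin{proof}
For archimedean $v$ this is the Schwarz lemma and compactness. Otherwise, translate $\phi$ in $J$ so that $\phi(0)=0$. Units on a disc have constant absolute value, and a semiabelian variety contains no affine line. By Raynaud's uniformization, $\phi$ thus lands in the kernel of reduction of the semiabelian model. So the bound $1$ holds for invariant differentials of that model. The norm of $\omega_i$ with respect to this lattice is $1$ away from $n_0$. It is continuous in the family at the other places, because the Hodge bundle extends to $\overline{\mathcal M}_\gamma$ over $\mathbb Z$.
\end{proof}

\subsection{Maps to the Jacobian}
Let $X$ be a curve of genus $g$ over $\Qb$. Choose a number field $K$ over which all maps $X\to Y$ that are nonconstant, and all endomorphisms of $J$, are defined. Put
\[
 M=\operatorname{Mor}_K(X,J)\otimes\bR,\qquad\cC=J(K)\otimes\bR\subset M.
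\]
Then $\dim M/\cC\leq4\gamma g$. Let $\bar{\mathcal P}=(p_1+p_2)^*\bar\Theta-p_1^*\bar\Theta-p_2^*\bar\Theta$ be the Poincar\'e bundle with its canonical metrics. For $x,y\in M$ write
\[
 xy=(x,y)^*\bar{\mathcal P}.
\]
This adelic line bundle on $X$ is symmetric and bilinear in $x,y$. Its height at $p$ is $\langle x(p),y(p)\rangle$, and $x^2=xx$ is nef. A dot always denotes an intersection number.

A map $x$ induces $x_*:\operatorname{Pic}(X)\to J$ by summing its values over a divisor. We write $xy^\dagger=x_*y^*\in\End(J)_\bR$, and $\dagger$ also for the Rosati involution. With traces taken on $H^1(Y,\bR)$, and for $c\in\cC$,
\begin{equation}\label{rules}
 \deg(xy)=\tr(xy^\dagger),\qquad c_*N=(\deg N)c,\qquad x_*(yc)=-xy^\dagger c.
\end{equation}
Put $\kappa=1/(2\gamma)$ and $\Delta_{fh}=\kappa(f^2+h^2)-fh$.

\begin{lem}\label{relations}
Let $f\neq h$ be maps $X\to Y$ of degree $d\geq1$.
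\begin{enumerate}
\item $ff^\dagger=d$, $\deg f^2=2\gamma d$, $f_*(f^2)=0$ and $f^2\cdot f^2\leq Cd$.
\item $\deg(fh)\leq2d$, $(f-h)_*\Delta_{fh}=0$, and $\Delta_{fh}\cdot\bar N\geq-C\deg N$ for nef $\bar N$.
\item $|\Delta_{fh}\cdot(f-h)^2|\leq Cd$.
\end{enumerate}
\end{lem}

\begin{proof}
On $Y\times Y$ the Poincar\'e bundle has class $p_1^*\xi+p_2^*\xi-\Delta_Y$, and on the diagonal it has class $2\gamma\xi$. This and the projection formula give (1); the self-intersection on $Y$ is bounded by \eqref{compare} and Theorem~\ref{zhang}. It also shows that $\Delta_{fh}$ is the pullback of $\mathcal O(\Delta_Y)$, with a metric for which the canonical section $\mathbf 1$ has norm at most $C_v$. With \eqref{induction} this gives (2).

For (3), note that $2(f-h)^2$ is the pullback of $4\bar\Theta$ by $f-h$. Replacing the canonical metric by the one with $\max_i\|s_i\|_v=1$ changes the intersection number by $O(d)$. Now apply \eqref{induction} to $\mathbf 1$. Its divisor is mapped to $(1:0:\dots:0)$, which has height zero. The new curvature measure is positive of mass $O(d)$, and is supported where $\|s_i\|_v=1$ for some $i\geq1$. There $\|\mathbf 1\|_v\geq C_v^{-1}$, because $s_i(p-p')/\mathbf 1$ is a regular section on $Y\times Y$. So the integrals contribute $O(d)$.
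\end{proof}

\begin{lem}\label{easy}
There are at most $\binom{4\gamma g+4\gamma d}{4\gamma d}$ maps $X\to Y$ of degree $d\geq1$.
\end{lem}

\begin{proof}
We use the polynomial method of \cite{DGS77}. For $f\neq h$, the integer $\deg(fh)$ lies in $[-2\gamma d,2d]$. So $x\mapsto\prod_{j=-2\gamma d}^{2d}(\deg(xh)-j)$ is a polynomial on $M/\cC$, of degree at most $4\gamma d$, which vanishes at all our maps except $h$. These polynomials are linearly independent.
\end{proof}

\section{Small equations for a minimal counterexample}\label{equations}

\subsection{The setting}\label{setting}
Let $\delta\leq1/10$ be small in terms of $\gamma$, and suppose that Theorem~\ref{main} fails for this $\delta$. For each $C_1\geq1$ choose an admissible $Y$ and a curve $X$ with $\log\#\Hol(X,Y)>C_1g^{1-\delta}$ and with $g$ minimal. Degrees are at most $g-1$, so Lemma~\ref{easy} gives $\log\#\Hol(X,Y)\leq Cg$. Thus $g\to\infty$ with $C_1$, and we may assume that $g$ is as large as we wish. No later constant depends on $C_1$.

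We write $A\les B$ if $A\leq Cg^{a\delta}B$, where $a$ depends only on $\gamma$, and $C$ may also depend on $\delta$. Let $d$ be the most frequent degree and let $\cF\subset M$ be the set of maps of degree $d$. By Lemma~\ref{easy},
\begin{equation}\label{sizes}
 \tfrac12g^{1-\delta}\leq\log\#\cF\leq Cg,\qquad g^{1-2\delta}\leq d\leq g.
\end{equation}

\begin{defn}
A subset $\cG\subset\cF$ is \emph{large} if $\log\#\cG\geq\frac34\log\#\cF$. Its \emph{height} is
\[
 H(\cG)=1+\frac1d\max_{f,h\in\cG}f^2\cdot h^2.
\]
We put $H=H(\cF)$.
\end{defn}

The maps in a large set generate $\Qb(X)$. Indeed, a proper subfield has genus at most $(g+1)/2$, so by minimality it carries at most $(\#\Hol(X,Y))^{0.6}$ maps.

\subsection{Coordinates and equations}
Fix a large set $\cG$.

\begin{lem}\label{coordinates}
There are $s=O(\log g)$ functions $u_i\in\{y_1\circ f_i,\,y_2\circ f_i\}$, with $f_i\in\cG$, which generate $\Qb(X)$ and whose multilinear monomials span a space $W$ with $g\les\dim W$.
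\end{lem}

\begin{proof}
Let $W\subset\Qb(X)$ be any finite-dimensional subspace. Suppose that $uW\cap W\neq0$ for both $u=y_1\circ f$ and $u=y_2\circ f$. Then these two functions are $w_1/w_2$ and $w_3/w_4$ with $w_i\in W$. The plane equation of $Y$ cuts out a subset of $W^4$ by equations of bounded degree. By B\'ezout's inequality it has at most $C^{\dim W}$ irreducible components. In each component, the points defining a nonconstant map form an open subset. It is covered by finitely many disjoint closed subsets, one for each map. So each component gives at most one map, and there are at most $C^{\dim W}$ such $f$.

Start from $W=\Qb$. As long as $C^{\dim W}<\#\cG$, we can double $\dim W$ by passing to $W+uW$. This takes $O(\log g)$ steps. Since $\deg u_1=O(g)$, another $O(\log g)$ functions suffice to generate the field.
\end{proof}

Put $\bar L=\sum u_i^*\bar{\mathcal O}(1)$ and $n=\deg L\les g$. By Theorem~\ref{zhang} for $\sum f_i^2$ and by \eqref{compare}, there is an infinite set of points $p$ with $h_{\bar L}(p)\les H(\cG)$. We call them \emph{small}. Let $X'\subset(\bP^1)^s$ be the image of $X$, and let $U_1,\dots,U_s$ be the affine coordinates.

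\begin{pro}\label{smalleq}
There are polynomials $P_1,\dots,P_{s-1}$ vanishing on $X'$, of degree $\les1$ and height $\les H(\cG)$, whose differentials are independent at the generic point of $X'$.
\end{pro}

\begin{proof}
Let $\theta=\sum\theta_i\,\partial/\partial U_i$, with $\theta_i\in\Qb(X)$, be a vector field along $X'$ which is not tangent to it. It suffices to find one such polynomial $P$ with $\theta P\neq0$ on $X'$, with bounds independent of $\theta$.

Let $r_j$ be the rank of the map $P\mapsto(P(u),(\theta P)(u))$ on polynomials of degree at most $j$ in each variable. Put $j_0=\lceil n/(\dim W-2)\rceil\les1$. We claim that
\begin{equation}\label{castelnuovo}
 r_j\geq r_{j-1}+2n\qquad(j>2j_0).
\end{equation}
We follow Castelnuovo's argument. A general multilinear polynomial $\lambda$ cuts $X'$ transversally in $n$ points, which are in linear general position in $\bP^{\dim W-2}$. At each such point $p$, choose a nonzero vector $v_p$ in the span of $\theta(p)$ and $T_pX'$ with $d\lambda(v_p)=0$. The $2n$ functionals $P(p)$ and $dP(v_p)$ factor through our map and vanish on multiples of $\lambda$. Some product $Q_p$ of $j_0$ multilinear polynomials vanishes at all the points except $p$. The products of $Q_p^2$ with affine functions show that the functionals are independent. Finally, the multiples of $\lambda$ have an image of dimension $r_{j-1}$. This proves \eqref{castelnuovo}.

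For $D=8j_0$ we obtain $\frac32Dn$ monomials on whose span the map is injective. By Theorem~\ref{siegel}, a nonzero $P$ in this span, of height $\les H(\cG)$, vanishes at $Dn+1$ small points. Then $P(u)=0$, and so $(\theta P)(u)\neq0$.
\end{proof}

\begin{cor}\label{discs}
For all but finitely many small points $p$ there are radii $\rho_v\leq1$ with $\sum n_v\log\rho_v^{-1}\les H(\cG)$ such that the following holds. At each place, the local inverse of $z=u_1-u_1(p)$ extends to an analytic map from $\{|z|_v<\rho_v\}$ to $X$, on which $|u_i-u_i(p)|_v\leq1$ for all $i$.
\end{cor}

\begin{proof}
Scale each $P_i$ so that one coefficient is $1$. The matrix $(\partial P_i/\partial U_j)_{j\geq2}$ is invertible at almost every $p$. Let $M_v\geq1$ bound the norms of its inverse at $p$ and of the polynomials $P_i(u(p)+U)$. Here we use the sum of the absolute values of the coefficients at archimedean places, and their maximum elsewhere. By Cramer's rule and the product formula, we can take $\sum n_v\log M_v\les H(\cG)$.

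In the centered variables the equations read $U'=\Phi(z,U')$, where $U'=(U_2,\dots,U_s)$. The polynomial map $\Phi$ has norm at most $M_v^2$, and each of its monomials is divisible by $z$ or has degree at least two. It therefore has a unique small fixed point, analytic in $z$, for $\rho_v=M_v^{-4}$ at finite places and $\rho_v=M_v^{-4}/4$ at the others. The resulting disc lies in $X'$ by the identity theorem, and it lifts to the normalization.
\end{proof}

\subsection{Two consequences}

\begin{pro}\label{scale}
For every large set $\cG$ one has $H\les H(\cG)$.
\end{pro}

\begin{proof}
Let $f\in\cF$, and let $p$ be as in Corollary~\ref{discs} and unramified for $f$. By Lemma~\ref{schwarz}, $|(f^*\omega_i/dz)(p)|_v\leq C_v/\rho_v$. These numbers are coordinates of the canonical image of $f(p)$. Hence $\langle f(p),f(p)\rangle\les H(\cG)$ by \eqref{compare}. Now apply Theorem~\ref{zhang} to $f^2+h^2$ for $f,h\in\cF$.
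\end{proof}

From now on $\bar L$ denotes the bundle constructed for $\cG=\cF$, and $k=\lfloor g^{1/4}\rfloor$.

\begin{pro}\label{auxiliary}
There is a nonzero section $\Sigma$ of $p_1^*L+p_2^*L$ on $X\times X$ which vanishes to order at least $k$ along the diagonal and satisfies $\sum n_v\log\sup\|\Sigma\|_v\les H$.
\end{pro}

\begin{proof}
We look for $\Sigma$ in $W\otimes W$, using a basis of monomials. At each of $2n+2kg+1$ small points $p$, we require that the first $k$ Taylor coefficients of $\Sigma(p,\cdot)$ at $p$ vanish. If $\Sigma$ vanishes to order $j<k$ along the diagonal, its $j$th coefficient is a section of $2L+jK_X$ with too many zeros. So $\Sigma$ vanishes to order $k$. We have $\les k^2g$ equations in $(\dim W)^2$ unknowns. Each has height $\les kH$ by Corollary~\ref{discs} and Cauchy's estimate. Theorem~\ref{siegel} gives a solution of height $\les k^3H/g+1\les H$.
\end{proof}

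\section{The spectrum of the intersection form}\label{spectrum}

Fix $f_0\in\cF$ and put $\bar B=f_0^2+H$, so that $\bar B\cdot\bar B\geq4\gamma dH$. We make $M$ Euclidean by
\[
 |x|^2=\frac{\bar B\cdot x^2}{(2\gamma+1)dH}.
\]
Then $\cF$ lies in the unit ball and $\deg x^2\leq Cd|x|^2$. On $\cC$ this is a positive multiple of the N\'eron--Tate norm. We identify symmetric tensors with self-adjoint operators. The symbol $\|\cdot\|$ denotes the Hilbert--Schmidt norm of a tensor. A tensor $T=\sum T_{ij}e_i\otimes e_j\in\operatorname{Sym}^2M$ defines the bundle $\sum T_{ij}e_ie_j$, and we use the same notation for both. Put
\[
 Q(T,T')=\frac{T\cdot T'}{dH}.
\]
By \eqref{lorentz} and polarization,
\begin{equation}\label{bounded}
 Q(x^2,y^2)\geq0,\qquad|Q(xy,x'y')|\leq C|x||y||x'||y'|.
\end{equation}
Applying Theorem~\ref{zhang} first to $f_0^2+\sum f_i^2$ and then to $\bar L+\bar B$, we get $\bar L\cdot\bar B\les gH$. So \eqref{lorentz} also gives
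\begin{equation}\label{Lbound}
 \bar L\cdot x^2\les gH|x|^2.
\end{equation}

Let $E\subset M$ be a subspace of dimension $r\les g$, with orthonormal basis $(e_i)$. For $T\in\operatorname{Sym}^2E$ define a bundle on $X\times X$ by
\[
 \bar M_T=\sum T_{ij}\,(e_i\circ p_1,e_j\circ p_2)^*\bar{\mathcal P}.
\]
Its restriction to the diagonal is $T$.

\begin{lem}\label{sign}
At every place, the measure $c_1(\bar M_T)^2$ is nonpositive.
\end{lem}

\begin{proof}
At an archimedean place, $c_1(\bar M_T)=i(\psi\,dz_1\wedge d\bar z_2+\bar\psi\,dz_2\wedge d\bar z_1)$ in local coordinates, and the claim follows.

At a finite place we use Gubler's formula \cite[\S6]{Gub10}. Take a canonically metrized bundle on an abelian variety, and a subvariety with a strictly semistable model. The top curvature measure on the subvariety is a sum over the strata $S$ of the special fiber. The term of $S$ is Lebesgue measure on its simplex, times a positive constant, times
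\[
 \deg_{\mathcal H}(\bar S)\,\det(b|_S).
\]
Here $\mathcal H$ is the induced class on the abelian part of the reduction, and $b|_S$ is the pullback to the simplex of the induced quadratic form on the real torus. The formula extends from ample to arbitrary classes, both sides being polynomial in the class.

We apply it to $X\times X\subset J_X\times J_X$. Since our class is numerically trivial on both factors, so is $\mathcal H$, and $b$ vanishes on both factors. Take a strictly semistable model of $X$ and a small resolution of its square, as in \cite[\S6]{GS95}. The skeleton is the square of the reduction graph, with each square cut along a diagonal.

For a vertex, $\bar S$ is birational to a product of two curves, and $\mathcal H$ comes from a class orthogonal to both fibers. So $\deg_{\mathcal H}(\bar S)\leq0$ by the Hodge index theorem for surfaces. On a square with coordinates $t_1,t_2$, the form $b$ is a multiple of $t_1t_2$. Its determinant is therefore nonpositive on triangles and zero on the sides. The curve attached to a diagonal is contracted in the abelian part, so it has degree zero.
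\end{proof}

\begin{lem}\label{fibers}
If $0\leq c\les H$, then $-\bar M_T\cdot\bar M_T\cdot p_i^*(\bar L+c)\les g^2H\|T\|^2$ for $i=1,2$.
\end{lem}

\begin{proof}
On $\{p\}\times X$ the bundle $\bar M_T$ equals $\sum e_jc_j$, with constants $c_j=(Te_j)(p)$, and has zero curvature. By Theorem~\ref{hodge} its self-intersection is $-\sum_{i,j}\langle e_ie_j^\dagger c_j,c_i\rangle$. On $H^1(Y,\bR)^r$, the matrix $(e_ie_j^\dagger)$ is the Gram operator of $(\alpha_j)\mapsto\sum e_j^*\alpha_j$ for the Hodge norms. Expand the $\alpha_j$ in an orthonormal basis and use $\deg x^2\leq Cd|x|^2$. We see that its eigenvalues are at most $Cd$.

The self-intersection above is the height at $p$ of the Deligne pairing $\langle\bar M_T,\bar M_T\rangle$ along $p_1$. Hence $\langle\bar M_T,\bar M_T\rangle+Cd\sum(Te_j)^2$ has nonnegative height function. We conclude by \eqref{positive} and \eqref{Lbound}.
\end{proof}

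The next statement improves by a power of $g$ on what \eqref{bounded} gives.

\begin{pro}\label{slices}
For every unit vector $u\in E$, the trilinear form $(x,y,z)\mapsto Q(ux,yz)$ on $E$ has Hilbert--Schmidt norm $\les g^{31/32}$.
\end{pro}

\begin{proof}
View $Q$ as an operator on $\operatorname{Sym}^2E$, with orthonormal eigenvectors $T_j$ and eigenvalues $\theta_j$. At most one eigenvalue is positive. By \eqref{bounded},
\begin{equation}\label{flat}
 \|QT\|_\op\leq C\sqrt r\,\|T\|,\qquad|\theta_j|\leq Cr.
\end{equation}
Put $\eta=g^{-1/16}$. Let $\mathcal T$ be the span of the $T_j$ with $\theta_j\leq-\eta g$, and let $q=\dim\mathcal T$. By \eqref{flat}, every unit vector $T\in\mathcal T$ satisfies $\|T\|_\op^2\les1/(\eta^2g)$.

\emph{Step 1: the auxiliary divisor.} Write $\operatorname{div}\Sigma=k\Delta_X+\sum\Gamma_i$, with irreducible $\Gamma_i$ and repetitions allowed. Rescale the metrics by constants so that $\|\Sigma\|_v\leq1$ on the nef bundle $\bar L'=p_1^*(\bar L+c)+p_2^*(\bar L+c)$, where $0\leq c\les H$. By \eqref{induction} and Lemma~\ref{sign},
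\begin{equation}\label{key}
 -k\,T\cdot T\leq-\bar M_T\cdot\bar M_T\cdot\bar L'+\sum_i\bar M_T\cdot\bar M_T\cdot\Gamma_i.
\end{equation}

\emph{Step 2: the residual curves.} Put $I=\sum e_j^2$ and $\bar Z=p_1^*I+p_2^*I$. Diagonalizing $T$ shows that both bundles $\|T\|_\op\bar Z\pm2\bar M_T$ are nef. Their product on $\Gamma_i$ is nonnegative, so
\[
 4\,\bar M_T\cdot\bar M_T\cdot\Gamma_i\leq\|T\|_\op^2\,\bar Z\cdot\bar Z\cdot\Gamma_i.
\]
By Theorem~\ref{hodge} on $\Gamma_i$, the quadratic form $T\mapsto\bar M_T\cdot\bar M_T\cdot\Gamma_i$ has at most one positive eigenvalue. So its \emph{trace} on $\mathcal T$ is $\les\bar Z\cdot\bar Z\cdot\Gamma_i/(\eta^2g)$. Moreover, by \eqref{induction}, \eqref{bounded} and \eqref{Lbound},
\[
 \sum_i\bar Z\cdot\bar Z\cdot\Gamma_i\leq\bar Z\cdot\bar Z\cdot\bar L'
 =2n\,I\cdot I+4(\deg I)\,I\cdot(\bar L+c)\les g^4H.
\]
Take the trace of \eqref{key} on $\mathcal T$, divide by $dH$ and use Lemma~\ref{fibers}. We obtain $k\eta gq\les gq+g^2/\eta^2$. Since $k\eta\asymp g^{3/16}$, this gives $q\les\eta g$.

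\emph{Step 3: conclusion.} The square of the norm in question is $\sum_j\theta_j^2|T_ju|^2$. By \eqref{flat} each term is at most $Cr$. So the $q+1$ or fewer indices with $\theta_j>0$ or $\theta_j\leq-\eta g$ contribute $\les\eta g^2$. The others contribute at most
\[
 \eta g\sum_{\theta_j<0}|\theta_j||T_ju|^2\leq\eta g\Bigl(Cr-\sum_iQ(ue_i,ue_i)\Bigr)\les\eta g^2.\qedhere
\]
\end{proof}

\section{Zeros of nonnegative quartic forms}\label{quartic}

This section is independent of the previous ones, and its constants are absolute. Let $\cG$ be a finite family of points in the unit ball of a Euclidean space $E$, and let $t>0$. For a probability measure $\nu$ on $\cG$, let $m_\nu$ be its mean and $A_\nu$ its covariance. Put
\[
 U(\nu)=-\log\det(1+tA_\nu).
\]

\begin{defn}
A probability measure on $\cG$ is \emph{$t$-stable} if it maximizes the sum of $2U$ and the Shannon entropy.
\end{defn}

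The idea of giving up some entropy in order to control a covariance is familiar from \cite{BKS17,Eld20}.

\begin{lem}\label{stable}
Let $\mu$ be $t$-stable, with mean $m$ and covariance $A$.
\begin{enumerate}
\item Every atom of $\mu$ has mass at most $e^{8t}/\#\cG$.
\item $\bE_\mu e^{\langle w,f-m\rangle}\leq e^{|w|^2/4t}$ for all $w\in E$.
\item There are measures $\nu_w$ on $\cG$ for $w\in E$, with $\nu_0=\mu$, whose means $m+x_w$ and covariances $A_w$ satisfy
\[
 |x_w|\leq\frac{2|w|}t,\qquad\|A_w-A\|\leq\frac{4|w|}{t^{3/2}},\qquad\bigl\|\bE_{\nu_w}(f-m-x_w)^{\otimes3}\bigr\|\leq\frac2t.
\]
\item If $w$ is a centered Gaussian vector with covariance $\tau\cdot\mathrm{id}$, and $R$ is a positive semidefinite operator, then $\bE\langle Rx_w,w\rangle\geq\tau\,\bE\tr(RA_w)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $B_\nu=t^{1/2}(1+tA_\nu)^{-1/2}$ and $\xi=f-m_\nu$. If $\bE_\nu\phi=0$, the derivatives of $U$ along $(1+\epsilon\phi)\nu$ at $\epsilon=0$ are
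\[
 U'=-\bE_\nu\phi|B_\nu\xi|^2,\qquad U''=\|B_\nu\bE_\nu[\phi\,\xi\otimes\xi]B_\nu\|^2+2|B_\nu\bE_\nu[\phi\xi]|^2.
\]
In particular $U$ is convex. Entropy has infinite slope at the boundary of the simplex, so all maximizers below have full support. The first order condition for $\mu$ says that $\mu(f)$ is proportional to $\exp(-2|B_\mu(f-m)|^2)$. This gives (1).

Let $D$ denote relative entropy, and put $V(\nu)=U(\nu)-U(\mu)-dU_\mu(\nu-\mu)$. By the first order condition, the maximality of $\mu$ means that $2V(\nu)\leq D(\nu\|\mu)$ for all $\nu$. Choose $\nu_w$, measurably in $w$, attaining
\[
 \Psi(w)=\max_\nu\bigl(\langle w,m_\nu-m\rangle+V(\nu)-D(\nu\|\mu)\bigr).
\]
Then $\nu_0=\mu$. The second order condition at $\nu=\nu_w$ is $U''\leq\bE_\nu\phi^2$. Taking $\phi$ linear along an eigenvector of $A_w$ gives $\|A_w\|_\op\leq1/t$, so $B_\nu^2\geq t/2$. Taking the coordinates of $\xi$ for $\phi$ and summing gives the bound on the third moment.

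For any $\nu$, the number $V(\nu)$ is the sum of $|B_\mu(m_\nu-m)|^2$ and the first order Taylor remainder of the convex function $-\log\det(1+t\,\cdot)$ between $A$ and $A_\nu$. Thus $D(\nu\|\mu)\geq t|m_\nu-m|^2$, which gives (2) by the Gibbs variational principle. Since $\Psi(w)\geq0$, we also get
\[
 \frac t2|x_w|^2+\frac{t^2}8\|A_w-A\|^2\leq V(\nu_w)\leq\langle w,x_w\rangle.
\]
This completes (3).

Finally, the convexity of $V$ and the first order condition at $\nu_w$ give
\[
 \Psi(w+w')\geq\Psi(w)+\log\bE_{\nu_w}e^{\langle w',f-m\rangle}.
\]
The function $\Psi$ is convex and Lipschitz. By Alexandrov's theorem, almost everywhere it has gradient $x_w$ and Hessian at least $A_w$. The singular part of its distributional Hessian is positive semidefinite. Gaussian integration by parts now gives (4).
\end{proof}

For a symmetric $4$-linear form $a$ we insert tensors in the obvious way. For example, $a(m^2,A)=\bE_\mu a(m,m,f-m,f-m)$.

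\begin{pro}\label{zeros}
Let $0<\epsilon\leq1$ and $\rho=\max(1,\dim E/t)$, where $t\geq1$. Let $a$ be a symmetric $4$-linear form, bounded by $1$ on unit vectors. Assume that
\begin{enumerate}
\item $a(x^4)\geq0$ for all $x\in E$, and $a(f^4)\leq\epsilon^2$ for all $f\in\cG$;
\item $\|a(u,\cdot,\cdot,\cdot)\|\leq\epsilon t$ for every unit vector $u$.
\end{enumerate}
Then the mean and covariance of a $t$-stable measure satisfy
\[
 |a(m^2+3A,m^2)|\leq C\epsilon,\qquad|a(m^2+A,A)|\leq C\rho^2\sqrt\epsilon.
\]
\end{pro}

\begin{proof}
Adding directions on which $a$ vanishes, we may assume $r=\dim E\geq t$. Expanding $a((f\pm\lambda u)^4)\geq0$ in $\lambda$, we get for unit vectors $u$
\begin{equation}\label{minimum}
 |a(f^3,u)|\leq C\sqrt{a(f^4)},\qquad a(f^2,u^2)\geq-C\sqrt{a(f^4)}.
\end{equation}
By the second inequality, the operator $R=a(m^2+A,\cdot,\cdot)+C\epsilon$ is positive semidefinite. Average the first one over $\nu_w$. The third central moment contributes at most $2\epsilon$, by hypothesis (2) and Lemma~\ref{stable}(3). So
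\begin{equation}\label{state}
 \bigl|a((m+x_w)^3,u)+3a(A_w,m+x_w,u)\bigr|\leq C\epsilon|u|\qquad(w,u\in E).
\end{equation}
The case $w=0$, $u=m$ is the first assertion.

Let $z$ be centered Gaussian with covariance $\mathrm{id}/r$. Put $\sigma=\sqrt\epsilon$ and $w=\sigma tz$. By Lemma~\ref{stable}(3), $|x_w|\leq2\sigma|z|$ and $\|A_w-A\|\leq4\sigma|z|/\sqrt t$. Hence the trace norm of $A_w-A$ is at most $4\sigma\sqrt\rho\,|z|$. Subtract \eqref{state} at $0$ from \eqref{state} at $w$, with $u=z$:
\[
 \bigl|\langle Rx_w,z\rangle+a(A_w-A,m,z)\bigr|\leq C\epsilon|z|+C\sigma^2\sqrt\rho\,|z|^3.
\]
By hypothesis (2), $\bE\|a(\cdot,\cdot,m,z)\|^2\leq\epsilon^2t^2/r$. So Cauchy--Schwarz gives $\bE|a(A_w-A,m,z)|\leq4\sigma\epsilon$, and therefore $\bE\langle Rx_w,z\rangle\leq C\epsilon\sqrt\rho$. On the other hand, Lemma~\ref{stable}(4) gives
\[
 \bE\langle Rx_w,z\rangle\geq\frac\sigma\rho\,\bE\tr(RA_w)\geq\frac\sigma\rho\bigl(\tr(RA)-C\sigma\sqrt\rho\bigr).
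\]
Thus $0\leq\tr(RA)\leq C\rho^2\sqrt\epsilon$, which gives the second assertion.
\end{proof}

\section{An upper bound for the height}\label{secupper}

We return to the setting of \S\ref{setting} and put $t=\frac1{100}\log\#\cF$. Let $\Lambda$ be the orthogonal complement of $\cC$ in $M$, and write $f=\lambda_f+c_f$ accordingly.

\subsection{The constant parts}
We have no bound for $\dim\cC$. The next lemma lets us apply Proposition~\ref{slices} nevertheless.

\begin{lem}\label{constants}
There are a subspace $E\subset M$ of dimension $\les g$ and a set $\cF_1\subset\cF$ with $\#\cF_1\geq\frac12e^{-8t}\#\cF$, all of whose elements are within distance $1/g$ of $E$.
\end{lem}

\begin{proof}
For $f,h\in\cF$, Lemma~\ref{relations} gives
\[
 0=(f-h)_*\Delta_{fh}=\kappa f_*(h^2)-\kappa h_*(f^2)-f_*(fh)+h_*(fh).
\]
Fix $h$ and substitute $f=\lambda_f+c_f$. By \eqref{rules}, the terms containing $c_f$ add up to $-\phi(fh^\dagger)c_f$, where
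\[
 \phi(T)=\tr T-T-2\kappa T^\dagger\qquad(T\in\End(J)_\bR).
\]
Hence $f\mapsto\phi(fh^\dagger)c_f$ agrees on $\cF$ with a polynomial of degree at most two in $\lambda_f$.

Let $\mu$ be a $t$-stable measure on $\cF$, with mean $m$. Let $\pi$ be the orthogonal projection of $\cC$ onto an $\End(J)$-stable subspace. It commutes with $\End(J)$, because the Rosati involution is the adjoint. Put $S=\bE_\mu(\pi c_f\otimes\pi c_f)$ and consider the kernel
\[
 \mathcal K(f,h)=d^{-1}\bigl\langle\phi(f(h-m)^\dagger)\,\pi c_f,\ \pi c_h\bigr\rangle
\]
on $L^2(\mu)$, formed with the inner product of $M$. By the previous paragraph it has rank at most $Cg^2$. So, for independent $f$ and $h$,
\begin{equation}\label{rank}
 \bigl(\bE\,\mathcal K(f,f)\bigr)^2\leq Cg^2\,\bE\,\mathcal K(f,h)^2.
\end{equation}

The endomorphism $xy^\dagger$ has norm at most $Cd|x||y|$. By Lemma~\ref{stable}(2), for fixed $x$ in the unit ball, $d^{-1}x(h-m)^\dagger$ has norm $\les g^{-1/2}$ outside an event of probability $g^{-20}$. Expanding in an orthonormal basis of $\End(J)_\bR$, we get
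\[
 \bE\,\mathcal K(f,h)^2\les g^{-1}\|S\|_\op\tr S+g^{-20}.
\]
On the diagonal, $f(f-m)^\dagger=T_0-(f-m)m^\dagger$, where $T_0=d-mm^\dagger=\bE(f-m)(f-m)^\dagger$ is positive semidefinite. By Lemma~\ref{relations}, $\tr T_0=\frac12\bE\deg(f-h)^2\geq d$. The eigenvalues of $T_0$ on $H^1(Y,\bR)$ have even multiplicity, so they are at most $\frac12\tr T_0$. Since $1+2\kappa\leq\frac32$, we have $\phi(T_0)\geq d/4$. Therefore
\[
 \bE\,\mathcal K(f,f)\geq\tfrac18\tr S-Cg^{-20}.
\]
Now \eqref{rank} shows that $\tr S\les g\|S\|_\op$ whenever $\tr S\geq g^{-4}$.

Start with $\pi=\mathrm{id}$, and repeatedly remove the $\End(J)$-span of a top eigenvector of $S$. Each step removes at most $4\gamma^2$ dimensions and decreases $\tr S$ by at least $\|S\|_\op$. After $\les g$ steps, $\tr S\leq g^{-4}$. Take $E=\Lambda\oplus\ker\pi$ and $\cF_1=\{f:|\pi c_f|\leq1/g\}$, and use Markov's inequality and Lemma~\ref{stable}(1).
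\end{proof}

\subsection{The bound}

\begin{thm}\label{upper}
In the setting of \S\ref{setting}, $H\leq g^{1/5}$.
\end{thm}

\begin{proof}
Suppose that $H>g^{1/5}$. We write $\approx$ for equality up to an error $\les g^{-1/80}$, and $\preceq$ for an inequality up to such an error. Let $a$ be the symmetric form with $a(x^4)=Q(x^2,x^2)$, so that
\[
 a(x^3,y)=Q(x^2,xy),\qquad3a(x^2,y^2)=Q(x^2,y^2)+2Q(xy,xy).
\]
By Lemma~\ref{relations}(1), $a(f^4)\leq C/H$ on $\cF$.

Let $\mu$ be a measure on $\cF_1$ which is $t$-stable for the family of projections of $\cF_1$ to $E$. Put $m=\bE_\mu f$ and $S=\bE_\mu f^2$, and set
\[
 \alpha=Q(m^2,m^2),\qquad\beta=Q(S,m^2),\qquad D=Q(S,S).
\]
By Proposition~\ref{slices}, a constant multiple of $a|_E$ satisfies the hypotheses of Proposition~\ref{zeros} with $\epsilon=g^{-1/40}$. Projecting to $E$ changes all our quantities by $O(1/g)$. We obtain
\begin{equation}\label{wick}
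 3a(S,S)\approx3a(S,m^2)\approx2\alpha.
\end{equation}

Now we use the geometry of $Y$. Below $f$ and $h$ are independent with law $\mu$. The event $f=\pm h$ is negligible by Lemma~\ref{stable}(1). By \eqref{minimum}, $Q(f^2,fx)\approx0$ for $|x|\leq1$. So Lemma~\ref{relations}(3) reads $Q(fh,fh)\approx-\kappa Q(f^2,h^2)$. Averaging gives
\begin{equation}\label{pair}
 3a(S,S)\approx(1-2\kappa)D.
\end{equation}
Since $\bE\Delta_{fh}=2\kappa S-m^2$, Lemma~\ref{relations}(2) gives
\begin{equation}\label{mumford}
 \alpha\preceq2\kappa\beta,\qquad\beta\preceq2\kappa D.
\end{equation}

If $\gamma\geq3$, these relations give $(1-2\kappa)D\preceq8\kappa^2D$. As $8\kappa^2<1-2\kappa$, we get $D\approx0$.

Let $\gamma=2$. By Lemma~\ref{relations}, the quadratic form $x\mapsto\Delta_{fh}\cdot x^2+C\deg x^2$ is positive semidefinite. It is $O(d)$ at $f-h$ and $O(dH)$ at $m$. By Cauchy--Schwarz, $Q(\Delta_{fh},(f-h)m)\approx0$. The hyperelliptic involution shows that $-h\in\cF$, so the same holds with $-h$ in place of $h$. Subtracting the two relations gives
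\[
 \kappa Q(f^2,hm)+Q(fh,fm)\approx0.
\]
Averaging, we find $3a(S,m^2)\approx(1-2\kappa)\beta$. By \eqref{wick} and \eqref{pair}, $D\approx\beta$, while $\beta\preceq D/2$ by \eqref{mumford}. Again $D\approx0$.

In both cases, choose $f_1$ with $Q(f_1^2,S)\leq D$, and let $\cG=\{h\in\cF_1:Q(f_1^2,h^2)\leq2D\}$. Then $\mu(\cG)\geq\frac12$. So $\#\cG\geq\frac14e^{-16t}\#\cF$, and $\cG$ is large. Put $H'=1+2DH$. Inequality \eqref{lorentz}, with $f_1^2+H'$ in place of $\bar B$, gives $H(\cG)\leq CH'$. By Proposition~\ref{scale}, $H\les1+g^{-1/80}H$. This contradicts $H>g^{1/5}$.
\end{proof}

\section{A lower bound for the height}\label{seclower}

\subsection{Random jets}
Choose an archimedean place $v$ with probability $n_v$. Then choose a unit tangent vector of the hyperbolic surface $X_v$, uniformly at random. It determines a universal covering of $X_v$ by the unit disc. For $x\in M$, write the pullback of $x^*\omega_i$ to the disc as $\varphi_i(z)\,dz$. Let $\ell_1(x),\dots,\ell_{6\gamma}(x)$ be the real and imaginary parts of the numbers $\varphi_i(0),\varphi_i'(0),\varphi_i''(0)$. These random linear forms vanish on $\cC$, and we regard them as vectors in $\Lambda$.

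\begin{lem}\label{sites}
For $f\in\cF$ one has $|\ell_a(f)|\leq C$. For $x\in M$,
\[
 \bE\sum_i|\varphi_i(0)|^2\geq\frac cg\deg x^2,\qquad\bE\,\ell_a(x)^2\leq C|x|^2,\qquad\bE\,\ell_a(x)^4\leq CH|x|^4.
\]
\end{lem}

\begin{proof}
The first bound follows from Lemma~\ref{schwarz} and Cauchy's estimate. Let $\varrho_x$ be the density of $c_1(x^2)$ with respect to hyperbolic area. It is comparable to $\sum|x^*\omega_i|^2$ and has integral $\deg x^2$. Let $\mathcal A$ be convolution with a fixed smooth, nonnegative, compactly supported radial kernel on the hyperbolic plane, positive at the origin. The mean value inequality gives $\ell_a(x)^2\leq C\mathcal A\varrho_x$ at the chosen point. As the area is $4\pi(g-1)$, the two bounds on second moments follow.

Put $\bar N=x^2-b\bar B$, where $b=\deg x^2/\deg B\leq C|x|^2$. Then $\deg N=0$ and
\[
 -\bar N\cdot\bar N\leq2b\,\bar B\cdot x^2\leq CdH|x|^4.
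\]
Its curvature has density $\varrho=\varrho_x-b\varrho_{f_0}$. Apply Theorem~\ref{hodge} after twisting the archimedean metrics by smooth functions $\psi_v$:
\[
 \sum_{v\mid\infty}n_v\Bigl(2\int\psi_v\varrho-C\int|\nabla\psi_v|^2\Bigr)\leq-\bar N\cdot\bar N.
\]
The operator $\mathcal A$ is self-adjoint. By Schur's test, $\|\nabla\mathcal A\psi\|_2\leq C\|\psi\|_2$ on every closed hyperbolic surface. Taking $\psi_v=c\mathcal A^2\varrho$ gives $\sum n_v\|\mathcal A\varrho\|_2^2\leq CdH|x|^4$. Since $\varrho_{f_0}\leq C$, the last bound follows.
\end{proof}

Call the jet \emph{good} if $|\ell_a|^2\leq g^{1+3\delta}$ for all $a$. Since $\bE|\ell_a|^2\leq Cg$, this fails with probability at most $Cg^{-3\delta}$.

\subsection{Localization}
Identify $f\in\cF$ with $\lambda_f\in\Lambda$; distinct maps remain distinct by Lemma~\ref{relations}. Let $f$ be uniform on $\cF$, and let $(W_s)$ be an independent Brownian motion in $\Lambda$. The conditional law of $f$ given $y=sf+W_s$ is
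\[
 \nu(f)\propto\exp\bigl(\langle y,f\rangle-s|f|^2/2\bigr).
\]
This is Eldan's stochastic localization \cite{Eld13,Eld20}. Its covariance $A$ and its third cumulant $\mathsf k$ satisfy
\[
 dA=\sum_i\mathsf k(e_i)\,d\beta_i-A^2\,ds,
\]
where $(e_i)$ is an orthonormal basis and $\beta$ is a Brownian motion. Put $B=t^{1/2}(1+tA)^{-1/2}$. By It\^o's formula,
\[
 \frac d{ds}\bE\tr A=-\bE\tr A^2,\qquad\frac d{ds}\bE\log\det(1+tA)\leq-\frac12\bE\sum_i\|B\mathsf k(e_i)B\|^2.
\]
We have $0\leq\tr A\leq1$ and $0\leq\log\det(1+tA)\leq t$. So we can fix $s\in[t,2t]$ with
\begin{equation}\label{time}
 \bE\tr A^2\leq2/t,\qquad\bE\sum_i\|B\mathsf k(e_i)B\|^2\leq4.
\end{equation}

Take the jet independent of $y$. For a sequence of indices $I$, let $\mathsf k_I$ be the joint cumulant of the $\ell_a(f)$, $a\in I$, under $\nu$. It is bounded in terms of the length $|I|$.

\begin{lem}\label{cumulants}
For $3\leq|I|\leq2w$, with $w$ as in Lemma~\ref{jets}, one has $\bE[\mathsf k_I^2\,\mathbf 1_{\mathrm{good}}]\les g^{-e}$, where $e=e(\gamma)>0$.
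\end{lem}

\begin{proof}
Let $P$ be the spectral projection of $A$ for the eigenvalues at most $g^{1/10}/t$. By \eqref{time}, the tensor $\mathsf k'=\mathsf k(P\,\cdot,P\,\cdot,\cdot)$ satisfies $\bE\|\mathsf k'\|^2\les g^{1/5-2}$. Consider the operator which sends a tensor $T$ to the function $T(\ell_a,\ell_b,\ell_c)\mathbf 1_{\mathrm{good}}$ of the jet. By Schur's test, H\"older's inequality and Lemma~\ref{sites}, its squared norm is at most
\[
 \sup_{\ell\ \mathrm{good}}\bE_{\ell'}\bigl|\langle\ell_a,\ell_a'\rangle\langle\ell_b,\ell_b'\rangle\langle\ell_c,\ell_c'\rangle\bigr|\les H^{3/4}g^{3/2}.
\]
Since $H\leq g^{1/5}$ by Theorem~\ref{upper}, we get $\bE[\mathsf k'(\ell_a,\ell_b,\ell_c)^2\mathbf 1_{\mathrm{good}}]\les g^{-3/20}$.

Put $\xi=f-m_\nu$ and $\epsilon_a=\ell_a(\xi-P\xi)$. By Lemma~\ref{sites} and \eqref{time},
\[
 \bE\,\epsilon_a^2\leq C\,\bE\tr A(1-P)\leq Ctg^{-1/10}\,\bE\tr A^2\leq Cg^{-1/10}.
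\]
The $\ell_a(\xi)$ are bounded, so $|\mathsf k_{abc}-\mathsf k'(\ell_a,\ell_b,\ell_c)|\leq C\,\bE_\nu(|\epsilon_a|+|\epsilon_b|+|\epsilon_a\epsilon_b|)$. This proves the case $|I|=3$ with $e=1/20$.

Now fix a good jet. The derivative of $\mathsf k_I$ with respect to $y$ in the direction $\ell_a$ is $\mathsf k_{Ia}$. Gaussian integration by parts gives
\[
 \bE\,\mathsf k_{Ia}^2=\bE\Bigl[\mathsf k_I\Bigl(\mathsf k_{Ia}\frac{\langle\ell_a,W_s\rangle}s-\mathsf k_{Iaa}\Bigr)\Bigr]\leq C\Bigl(1+\frac{|\ell_a|}{\sqrt s}\Bigr)\bigl(\bE\,\mathsf k_I^2\bigr)^{1/2}.
\]
Since $|\ell_a|/\sqrt s\les1$, the lemma follows by induction on $|I|$.
\end{proof}

\begin{thm}\label{lower}
In the setting of \S\ref{setting}, the inequality $H\leq g^{1/5}$ is impossible.
\end{thm}

\begin{proof}
By Lemma~\ref{jets}, the polynomial $F_i=\varphi_i(0)^w-R_i$ in the $\ell_a$ vanishes on $\cF$. So $\bE_\nu|F_i|^2=0$. This expectation is a polynomial with bounded coefficients in the cumulants $\mathsf k_I$, $|I|\leq2w$. Setting those with $|I|\geq3$ equal to zero turns it into the expectation of $|F_i|^2$ for the Gaussian law with the same mean and covariance. Since $\deg R_i<w$, the component of $F_i$ in the $w$th Wiener chaos has squared norm $w!\,(\Var_\nu\varphi_i(0))^w$. Therefore
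\[
 (\Var_\nu\varphi_i(0))^w\leq C\sum_{3\leq|I|\leq2w}|\mathsf k_I|.
\]
Apply Lemma~\ref{cumulants} to the good jets and the trivial bound to the others. If $\delta$ is small in terms of $\gamma$, we obtain
\begin{equation}\label{variance}
 \bE\sum_i\Var_\nu\varphi_i(0)\leq Cg^{-3\delta}.
\end{equation}

On the other hand, the mutual information of $f$ and $y$ is at most $s/2\leq\frac1{100}\log\#\cF$. By Fano's inequality, two independent samples $f,h$ from the random measure $\nu$ are distinct with probability at least $1/2$. In that case $\deg(f-h)^2\geq4d$ by Lemma~\ref{relations}. By Lemma~\ref{sites} and \eqref{sizes}, the left side of \eqref{variance} is thus at least $cd/g\geq cg^{-2\delta}$. This is a contradiction for large $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The finitely many smallness conditions imposed on $\delta$ depend only on $\gamma$. If the theorem failed for such a $\delta$, then \S\ref{target} and \S\ref{setting} would give minimal counterexamples of arbitrarily large genus. Theorems~\ref{upper} and \ref{lower} show that these do not exist.
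\end{proof}

\section{Discussions}\label{discuss}

The constant in Theorem~\ref{main} depends on $Y$ through the bounds in \S\ref{target}. When the height of $Y$ is large compared with $g$, the error terms in Lemma~\ref{relations} need not be negligible.

\begin{question}
Does Theorem~\ref{main} hold with $C$ and $\delta$ independent of $Y$?
\end{question}

One can also count maps to all targets of genus at least two, up to isomorphism of the target. Kani \cite{Kan86} showed that this number can be as large as $\exp(c\log^2g)$, so it has no polynomial bound.

\begin{question}
Is the number of subfields of genus at least two of a complex function field of genus $g$ at most $\exp(o(g))$?
\end{question}

\end{document}
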